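\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\newcommand{\CP}{\mathbf{CP}{}^{2}}
\newcommand{\CPb}{\overline{\mathbf{CP}}{}^{2}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Cx}{\mathbf{C}}
\newcommand{\x}{\times}
\newcommand{\bd}{\partial}
\newcommand{\sm}{\smallsetminus}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\title{Exotic homologically trivial group actions on rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinite families of exotic, homologically trivial actions of every nontrivial finite cyclic group. When the order is prime to $6$, the actions are on the standard $S^2\x S^2$ and are free away from four points. Every linear cyclic action on $\CP$ acquires infinitely many exotic copies after fixed points are blown up.
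\end{abstract}
\maketitle

\section{Introduction}

This paper concerns finite cyclic groups which act on a simply connected $4$-manifold without moving any homology class. An \emph{exotic copy} of a smooth action on $X$ is a smooth action on the same smooth manifold which is conjugate to it by a homeomorphism but not by a diffeomorphism. When we speak of infinitely many exotic copies, we mean that no two are smoothly conjugate, even up to an automorphism of the group.

Ue \cite{U} found exotic free actions on connected sums, and connected sums also underlie the nonfree examples of Sung \cite{S} and Baraglia \cite{Ba}. Fintushel, Stern and Sunukjian \cite{FSS} found infinite exotic families on irreducible manifolds by rim surgery on a fixed surface of positive genus. Real Seiberg--Witten theory has since detected exotic copies of complex conjugation on $\CP$ \cite{Mi,HKM}. The actions of \cite{FSS} are nontrivial on homology, and that paper ends by asking whether a simply connected $4$-manifold can have exotic homologically trivial actions of $\Z_d$ for $d>2$. Rim surgery is not available here, since the fixed set of such an action consists of points and spheres \cite{E}.

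We answer the question for every $d$. Recall that an action is \emph{pseudofree} if it is free off a finite set.

\begin{thm}\label{A}
Let $d>1$ be prime to $6$. There is a smooth circle action on $S^2\x S^2$ whose restriction to $\Z_d$ is pseudofree and has infinitely many exotic copies. These copies are homologically trivial, and none of them preserves a metric of positive scalar curvature.
\end{thm}

On slightly larger manifolds all orders occur, and the action being copied is holomorphic.

\begin{thm}\label{B}
Let $d\ge2$ and $k\ge6$. Then $\CP\#k\CPb$ is a toric surface in such a way that the action of some subgroup $\Z_d$ of the torus has infinitely many exotic copies. For $d$ odd it suffices that $k\ge3$, and for $d$ prime to $6$ that $k\ge2$.
\end{thm}

\begin{thm}\label{C}
Let $G$ be any nontrivial finite cyclic subgroup of the torus of a smooth projective toric surface; for instance, let $G$ act linearly and effectively on $\CP$. After finitely many blowups at fixed points of the torus, the action of $G$ has infinitely many exotic copies.
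\end{thm}

We know of no earlier exotic copy of a holomorphic, homologically trivial action of odd order on a closed simply connected $4$-manifold. Only the ordinary Seiberg--Witten invariants of closed manifolds are used. In particular, nothing depends on the recently announced exotic $4$-spheres \cite{O}.

The case $d=5$ of Theorem~\ref{A} shows the idea. The double of the cusp neighborhood $y^2=x^3+t$, $|t|\le1$, is $S^2\x S^2$. It is fibered by tori, with one cusp of each orientation, and $\Z_5$ permutes the smooth fibers freely. Perform the same knot surgery on the five fibers of an orbit. Vanishing cycles from the two halves have opposite framings, and for suitable knots this forces the result to be $S^2\x S^2$ again. But the cancellation does not descend to the orbit space. Resolving its four singular points and blowing up once gives $E(1)\#3\CPb$, where $E(1)$ is the rational elliptic surface, and our torus becomes an ordinary elliptic fiber. There the knot is visible.

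Knot surgery on an orbit of fibers was used by Chen and Kwasik \cite{CK} and by Chen \cite{Ch} to put actions on exotic manifolds. Torus fibrations with singular fibers of both orientations go back to Matsumoto \cite{Ma}, and Gompf \cite{G} used opposite vanishing cycles to dissolve fiber sums. The new point is Proposition~\ref{ell}: such a fibration can become holomorphic when one divides by a finite group and resolves.

\section{Knot surgery}\label{knot}

Let $T$ be a torus in an oriented $4$-manifold $X$, with a neighborhood
\[ \nu T=S^1\x V,\qquad V=\alpha\x D^2, \]
where $\alpha$ is a nonseparating circle on $T$. View $V$ as the exterior of one component of the Whitehead link, with $\alpha$ as its meridian, and let $J\subset V$ be the other component. For $n\ge1$, surgery on $J$ with coefficient $1/(2n)$ turns $V$ into the exterior $V_n$ of a twist knot $K_n$, with meridian $\alpha$, longitude $\bd D^2$, and Alexander polynomial
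\begin{equation}\label{alex}
\Delta_{K_n}(t)=1\pm2n\,(t-2+t^{-1}).
\end{equation}
Write $X_n$ for the result of replacing $S^1\x V$ by $S^1\x V_n$. This is knot surgery in the sense of \cite{FS}.

By \emph{cancelling disks} for $\alpha$ we mean two disjoint embedded disks in the exterior of $\nu T$, bounded by circles $\{1\}\x\alpha\x\{p\}$ and $\{1\}\x\alpha\x\{q\}$ with $p,q\in\bd D^2$, whose normal Euler numbers relative to the product framing add up to zero. The second half of the next proof is an argument of a kind familiar from \cite{Mo,I}.

\begin{prop}\label{smooth}
If $\alpha$ has cancelling disks, then $X_n$ is diffeomorphic to $X$.
\end{prop}

\begin{proof}
Let $\Lambda=S^1\x J$, and let $\mu$ and $\gamma$ be the meridian and longitude of $J$. Then $X$ and $X_n$ are the fillings of the exterior of $\Lambda$ along $\mu$ and $\mu+2n\gamma$. So it suffices to find a diffeomorphism of this exterior taking $\mu$ to $\mu+2n\gamma$.

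Each component of the Whitehead link bounds a disk which meets the other twice. Hence $\gamma$, $\alpha\x\{p\}$ and $\alpha\x\{q\}$ bound a pair of pants in the exterior of $J$ in $V$. Its normal bundle in $S^1\x V$ is trivialized by the $S^1$ direction, compatibly with the product framings of all three boundary circles. Adding the cancelling disks gives an embedded disk $D$ in the exterior of $\Lambda$, with boundary $\gamma$, over which the product framing extends.

Write $\bd\nu\Lambda=\gamma\x P$, where $P=S^1\x\mu$. The union $L$ of a collar of $\bd\nu\Lambda$ and a neighborhood of $D$ is obtained from $\gamma\x P\x I$ by attaching $D\x B$ along $\gamma\x B$, for a disk $B\subset P$. Rotation of $\gamma$ and of $D$ defines a circle action on $L$. The projection $P\to\mu=S^1$ extends to an invariant map $h:L\to S^1$, and
\[ \tau(z)=h(z)^{2n}\cdot z \]
is a diffeomorphism of $L$ taking $\mu$ to $\mu+2n\gamma$.

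The inner boundary of $L$ has orbit space $P\sm\operatorname{int}B$, with fixed points over $\bd B$. On this punctured torus $h$ is homotopic to a map which equals $1$ outside a band around a proper arc. The preimage of the band is $S^2\x I$. Thus on the inner boundary $\tau$ is isotopic to the twist of $S^2\x I$ by $2n$ full rotations. This twist is isotopic to the identity since $\pi_1SO(3)=\Z_2$. Therefore $\tau$ extends over the exterior of $\Lambda$.
\end{proof}

The topological counterpart is a surgery argument in the manner of Kim and Ruberman \cite{KR}.

\begin{prop}\label{top}
Let $T$ lie in the interior of a compact oriented $4$-manifold $W$ with $\pi_1(W)=\Z_d$. Suppose that $\pi_1(T)\to\pi_1(W)$ is trivial, and that $\alpha\x\{p\}$ is nullhomotopic in the exterior of $\nu T$. Then $\pi_1(W_n)$ and $\pi_1(W)$ are the same quotient of the group of the exterior, and there is a homeomorphism $W_n\to W$ which induces this identification and is the identity on the boundary.
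\end{prop}

\begin{proof}
The meridian $\alpha$ normally generates $\pi_1(V_n)$. By van Kampen's theorem, both groups are therefore obtained from that of the exterior by killing $\bd D^2$.

We may obtain $V_n$ from $V$ by $0$-surgery on $J$ and $(-2n)$-surgery on a meridian of $J$. These circles are nullhomotopic and their framings are even, so both the projection to $V$ and the stable framing coming from $S^3$ extend over the trace. The trace is thus a normal cobordism, relative to $\bd V$, from the identity of $V$ to a homology equivalence $V_n\to V$. Multiply it by $S^1$ and add the product cobordism on the rest of $W$. We get a normal cobordism, relative to $\bd W$, from the identity to a map $\phi:W_n\to W$ which is an isomorphism on $\pi_1$.

The universal cover of $W$ is trivial over $\nu T$. So the algebraic mapping cone of $\phi$ over $\Z[\Z_d]$ is, up to simple equivalence, induced from an acyclic based complex over $\Z$. Hence $\phi$ is a simple homotopy equivalence. Since $L_5^s(\Z[\Z_d])=0$ (see \cite{HT}), the normal cobordism can be surgered to an $s$-cobordism. A $5$-dimensional $s$-cobordism with finite fundamental group is topologically a product relative to the boundary \cite[7.1A]{FQ}.
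\end{proof}

\section{Torus fibrations and circle actions}\label{models}

We use the language of toric surfaces \cite{Fu}. A strictly convex cone $\la v,v'\ra$ on primitive vectors of $\Z^2$ describes a cyclic quotient of $\Cx^2$ with an action of $T^2=\R^2/\Z^2$. Its smooth subdivisions describe resolutions, not necessarily minimal. In these local models \emph{the circle} is always the subgroup of $T^2$ in the direction $(1,0)$.

The \emph{height} of a ray is the second coordinate $b$ of its primitive vector. The corresponding curve is fixed by the circle if $b=0$, and otherwise has isotropy $\Z_{|b|}$. If $\det(v,v')=1$ and the heights are $b,b'$, then the circle has weights $(b',-b)$ at the fixed point. Weights matter only up to order and a common sign. We call a cone a \emph{saddle} if $bb'>0$ and \emph{extremal} if $bb'<0$. Reversing orientation exchanges the two types.

Let $G=\Z_d$, $d\ge2$. We describe three closed orbifolds $Z$, each with commuting actions of the circle and of $G$ and with an equivariant map $f:Z\to S^2=\Cx\cup\{\infty\}$. We put $Y=Z/G$, and divide the circle by its kernel when it acts on $Y$.

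\subsection*{Models I and II}
Let $N$ be the family of projective cubics over the disk $|t|\le1$ given by
\[
\begin{array}{llll}
\text{I.} & y^2=x^3+t, & m=6, & d\text{ prime to }6,\\
\text{II.} & y^2=x^3+tx, & m=4, & d\text{ odd}.
\end{array}
\]
The circle acts with weights $(2,3,m)$ on $(x,y,t)$. Let $Z=N\cup-N$ be the double, let $f$ be $t$ on $N$ and $1/\bar t$ on $-N$, and let $G$ be the subgroup of order $d$ of the circle.

The circle has two fixed points in $N$. One is the point at infinity of the fiber $t=0$, where the coordinates $(x/y,t)$ have weights $(-1,m)$. Its cone is the saddle $\la(1,m),(0,1)\ra$. The other is the origin, which is extremal. In Model I it is a smooth point with weights $(2,3)$. In Model II it is a double point $\Cx^2/\pm1$, where $x=u^2$, $y=uw$, $t=w^2-u^4$, and $(u,w)$ has weights $(1,2)$. The mirror image of the origin is therefore the saddle
\begin{equation}\label{saddle}
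\la(1,2),(1,3)\ra\ \text{ in Model I},\qquad \la(1,2),(1,4)\ra\ \text{ in Model II}.
\end{equation}
The exceptional orbits in $N$ lie on three disks, each meeting $\bd N$ in one orbit. Their isotropy orders are $2,3,6$ in Model I and $2,4,4$ in Model II. So $G$ is free away from the fixed points. The cones of $Y$ are obtained from those of $Z$ by multiplying first coordinates by $d$.

In Model I, $N$ is the cusp neighborhood, a $4$-ball with a $0$-framed $2$-handle attached along a trefoil. Its double is $S^2\x S^2$ \cite{GS}.

\subsection*{Model III}
Here $d$ is even. Write the second Hirzebruch surface $H$ as the set of $z\in\Cx^4$ with $|z_1|^2+|z_3|^2=|z_2|^2+|z_4|^2=1$, modulo
\[ z\sim(\lambda z_1,\ \eta z_2,\ \lambda z_3,\ \lambda^2\eta z_4),\qquad |\lambda|=|\eta|=1. \]
The curves $C_i=\{z_i=0\}$ have rays $(1,1),(0,1),(-1,1),(0,-1)$. Put
\[ f_0(z)=\frac{\bar z_3z_4+z_1z_2}{\bar z_1z_4-z_2z_3}. \]
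For fixed $(z_1,z_3)$ this is a M\"obius transformation of $z_4/z_2$. So $f_0$ is the projection of a smooth $S^2$-bundle, and inspection shows that each $C_i$ is a section.

Let $Z$ be the quotient of $H$ by $(z_1,z_2)\mapsto(-z_1,-z_2)$. It is the toric orbifold with four double points and rays
\[ v_1=(2,1),\quad v_2=(0,1),\quad v_3=(-2,1),\quad v_4=(0,-1). \]
Define $f(z)=f_0(z_1^2,z_2^2,z_3^2,z_4^2)$. Squaring and normalizing the coordinates gives a double cover $Z\to H$ branched over the $C_i$, with deck transformation $\kappa=(0,\frac12)\in T^2$. Hence $f$ is a bundle over $S^2\sm\{0,\infty\}$, and its fiber is a double cover of $S^2$ branched at four points, a torus. The saddle $\la v_1,v_2\ra$ and the extremal cone $\la v_3,v_4\ra$ lie over $\infty$, and the other two cones lie over $0$.

The circle acts on $f$ with weight $1$, and $\kappa$ preserves $f$. Let $G\subset T^2$ be generated by $(\frac1d,\frac12)$. It has order $d$ and rotates $S^2$ faithfully. It acts faithfully on the curve of a ray $(a,b)$ exactly when
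\begin{equation}\label{free}
\gcd(b-ad/2,\ d)=1 .
\end{equation}
This holds for each $v_i$. The map $(a,b)\mapsto(ad/2-b,\,2b)$ identifies the lattice of $Y$ with $\Z^2$, and the rays of $Y$ are
\begin{equation}\label{rays}
(d-1,2),\quad(-1,2),\quad(-d-1,2),\quad(1,-2).
\end{equation}

\medskip
The three models have the following features in common.

\begin{prop}\label{common}
\begin{enumerate}
\item[(a)] The circle has four fixed points on $Z$, the \emph{vertices}. Away from them $Z$ is smooth and $G$ acts freely. One saddle and one extremal vertex lie over each pole of $S^2$.
\item[(b)] The map $f$ is a torus bundle away from the poles, and $G$ rotates $S^2$ faithfully. If $M\subset Y$ is the part lying over the equator, then $M/S^1$ is a $2$-sphere.
\item[(c)] The exceptional orbits in $Y$ lie on spheres, each of which joins vertices over different poles and meets $M$ in one orbit.
\item[(d)] Each closed saddle cone of $Y$ contains a lattice vector of height $1$.
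\end{enumerate}
\end{prop}

\begin{proof}
Parts (a)--(c) can be read from the descriptions above. The quotient $M/S^1$ is a torus modulo a rotation of order $6$, $4$ or $2$. For (d), in Models I and II one saddle has $(0,1)$ as an edge. By \eqref{saddle} the other contains a vector of height $1$ provided that $[d/3,d/2]$, respectively $[d/4,d/2]$, contains an integer. This is so for $d\ge5$, respectively $d\ge3$. In Model III, \eqref{rays} shows that the saddles contain $(0,1)$ and $(-1,1)$.
\end{proof}

The cones \eqref{saddle} themselves contain no lattice vector of height $1$. Property (d) is what we gain by passing to the quotient.

Call a manifold $X$ \emph{admissible} if it is obtained from $Z$ by smooth subdivisions of the four cones, which in Model III are required to include the ray $(1,2)$. Both the circle and $G$ act on $X$. In each model there is a smallest admissible manifold, and the others are its blowups. Let $\Sing(X)$ be the set where $G$ is not free. It lies over the vertices and consists of points and chains of spheres.

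\begin{prop}\label{toric}
Each of the following complete fans, and each of its smooth subdivisions, defines a toric surface which is equivariantly diffeomorphic to an admissible manifold, with $G$ acting as a subgroup of $T^2$:
\[
\begin{array}{ll}
\text{\rm I.} & (0,-1),(1,2),(1,3),(0,1),(-1,-6);\\
\text{\rm II.} & (0,-1),(1,2),(1,3),(1,4),(0,1),(-1,-4);\\
\text{\rm III.} & (0,-1),(1,0),(2,1),(1,1),(1,2),(0,1),(-1,1),(-2,1),(-1,0).
\end{array}
\]
For every admissible $X$, the complement $X\sm\Sing(X)$ is simply connected.
\end{prop}

\begin{proof}
Model III is toric by construction. For the others we use Fintushel's classification of circle actions \cite{F1,F2}, in the following case. Suppose that the fixed points are isolated, the orbit space is $S^3$, and the nonfree orbits project to disjoint arcs. Then the action is determined by the sequence of weights at the fixed points along each arc.

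In Models I and II the orbit space $N/S^1$ is a regular neighborhood of an arc, the image of the fiber $t=0$. So $Z/S^1=S^3$. In Model I blow up the origin of $N$. The two arcs then carry the weights
\[ (1,2),(2,-3),(3,-1)\qquad\text{and}\qquad(1,6),(6,-1). \]
In Model II resolve both double points minimally. The origin yields $(1,2)$ and $(4,-1)$, its mirror image yields $(2,-3)$ and $(3,-4)$, and the arcs carry
\[ (1,2),(2,-3),(3,-4),(4,-1)\qquad\text{and}\qquad(1,4),(4,-1). \]
These are also the data of fans I and II. The two weights at each fixed point have different absolute values. So the equivariant diffeomorphism can be made diagonal and complex linear or antilinear near each fixed point, and then it lifts to all toric blowups.

In a smooth toric surface, the complement of a union of toric curves has fundamental group $\Z^2$ modulo the remaining rays. In each of the three fans, the rays whose curves are not in $\Sing(X)$ generate $\Z^2$. In I and II they include $(0,1)$ and $(1,2)$. In III, by \eqref{free}, they include $(0,1)$, together with $(1,1)$ if $4\mid d$ and $(1,2)$ if $4\nmid d$. On $S^2\x S^2$ the set $\Sing(X)$ is finite. Finally, blowing up a fixed point adds to $X\sm\Sing(X)$ only a set of codimension two, so simple connectivity persists.
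\end{proof}

Let $T_1,\dots,T_d\subset X$ be the fibers of $f$ over an orbit of $G$ on the equator, with the product neighborhoods given by $f$.

\begin{prop}\label{disks}
Let $X$ be admissible. There is a nonseparating circle $\alpha\subset T_1$ which has cancelling disks in the exterior of $\bigcup\nu T_j$, and whose pushoff is nullhomotopic in the complement of $\Sing(X)$ in that exterior.
\end{prop}

\begin{proof}
By general position it suffices to treat the smallest admissible $X$.

In Models I and II add a term $\epsilon x^2$ to the cubic, with $\epsilon>0$ small. This changes neither $N$ nor the fibration of its boundary, up to diffeomorphism. (Near the double point in Model II, the substitution $t\mapsto t+\epsilon x$ trivializes the deformation.) There is now an irreducible nodal fiber, over $t=0$ in Model I and over $t=\epsilon^2/4$ in Model II. Its thimble along the real axis is an embedded disk in $N$ which misses the double point. Its boundary is a nonseparating circle $\alpha$ in the fiber $T_1$ over $t=1$, and we may assume that it misses the fixed points. This disk and its mirror image in $-N$ have opposite Euler numbers, so they give cancelling disks. Each of them misses $\Sing(X)$.

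In Model III we first move the $T_j$ close to the fiber over $\infty$ by an equivariant isotopy. Near the vertex $z_1=z_2=0$ take $z_3,z_4>0$, and put $x=\bar z_1-z_2$ and $y=z_1+\bar z_2$. Then
\[ 1/f=x\bar y+O\big((|x|+|y|)^4\big)\qquad\text{on }\Cx^2/\pm1 . \]
After rescaling, the error is as small as we please on compact sets. So we may work with the function $x\bar y$ and its fibers over the $d$th roots of unity. The change from $(z_1,z_2)$ to $(x,y)$ is a multiple of an element of the connected group $SO(4)$. Hence the minimal resolutions for these two complex structures are diffeomorphic, by the identity outside an arbitrarily small neighborhood of the vertex.

For $s>0$ consider the disk $\{x=sy,\ s|y|^2\le1\}/\pm1$. Its boundary is a core of the annulus $x\bar y=1$, and its interior lies over $[0,1)$. Let $\alpha$ be the boundary for $s=1$. The annulus double covers a disk containing two of the four branch points of the fiber, so $\alpha$ is nonseparating. For different $s$ the proper transforms of these disks are disjoint. Thus they have Euler number zero, and two parallel copies of one of them are cancelling disks.

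Lastly, $\alpha$ can be pushed along its disk into a small punctured neighborhood of the vertex which misses the $\nu T_j$. The free part of the resolved neighborhood is simply connected, because the rays used at the end of the proof of Proposition~\ref{toric} all lie in $\la v_1,v_2\ra$. This gives the required nullhomotopy.
\end{proof}

\section{Orbit spaces and Seiberg--Witten invariants}

Let $T\subset M\subset Y$ be the common image of the $T_j$. Resolve $Y$ by any smooth subdivisions of its cones which include a ray of height $0$ in each extremal cone and a ray of height $1$, possibly an edge, in each saddle. This is possible by Proposition~\ref{common}(d). Call the resulting closed manifold $\wh Y$.

\begin{prop}\label{ell}
For some $r\ge0$ there is an orientation-preserving diffeomorphism $\wh Y\cong E(1)\#r\CPb$ which takes $T$ to a smooth elliptic fiber.
\end{prop}

\begin{proof}
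The circle permutes the fibers in $M$ transitively. If $\Z_m$ is the stabilizer of $T$, then $M=(T\x S^1)/\Z_m$ and $T/\Z_m=S^2$. The hypersurface $M$ cuts $\wh Y$ into two halves. We show that each half $Q$ is, relative to $M$, a resolution of $(T\x D^2)/\Z_m$.

The fixed set of the circle in $Q$ consists of one sphere $\Sigma$, coming from the ray of height $0$, and isolated points. Each isolated point lies between two rays whose heights have the same sign, so its two weights have opposite signs.

We have $Y/S^1=S^3$; this was seen above in Models I and II, and in Model III it holds because $Y$ is toric and the fixed points are isolated. The sphere $M/S^1$ cuts $S^3$ into two balls. Introducing $\Sigma$ removes a smaller open ball from the orbit space. So $Q/S^1=S^2\x[0,1]$, with $\Sigma$ at level $0$ and $M$ at level $1$.

The isolated fixed points and exceptional orbits of $Q$ project to disjoint arcs, some of which may be single points. They come from the two subdivided cones, and they are interrupted at each ray of height $\pm1$. There is such a ray in the saddle by our choice, and the two rays next to $\Sigma$ are of this kind. It follows that no arc meets level $0$, and that \emph{no arc has both ends at level $1$}. Each arc therefore has a free end and can be shrunk along itself. So we may choose the product structure to make the arcs lie in distinct vertical segments $\{p\}\x[0,1]$.

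At the lower end of an arc, the coordinate axis which does not belong to the arc has weight $\pm1$. Prolong the arc along the image of this axis, vertically down to level $0$. The preimage of the prolonged arc is a chain of invariant spheres $S_1,\dots,S_l$, with $S_1$ meeting $\Sigma$ transversely. If the arc reaches level $1$, the chain is followed by a disk of exceptional orbits.

Orient the normal bundle of $\Sigma$, and each $S_i$ at its lower pole, by the circle action. Let $w_i>0$ be the weight of $S_i$, so $w_1=1$, and put $w_0=0$. At the upper pole of $S_i$ the weights are $(-w_i,w_{i+1})$. For $i=l$ this defines $w_{l+1}$. Because the two weights at each of these points have opposite signs, consecutive spheres meet positively and $w_{l+1}>0$. The weights give
\[ S_i\cdot S_i=-\,\frac{w_{i-1}+w_{i+1}}{w_i}. \]
Define $u_0=(1,0)$, $u_1=(0,1)$ and $u_{i+1}=-(S_i\cdot S_i)u_i-u_{i-1}$. Then $\det(u_i,u_{i+1})=1$ and $u_i$ has height $w_i$. Since $w_i>0$ for $i\ge1$, these vectors subdivide the strictly convex cone $\la u_0,u_{l+1}\ra$. An invariant neighborhood of the chain is the linear plumbing with these weights. It is therefore a toric resolution of this cone, that is, of a cyclic quotient point of order $w_{l+1}$ with one axis fixed. If the arc does not reach level $1$, then $w_{l+1}=1$ and the chain is an iterated blowup of a smooth point.

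Collapse every chain to its cone point. In the resulting orbifold the image of $\Sigma$ is the whole fixed set, and the exceptional orbits lie over complete vertical segments. So the orbifold is a tubular neighborhood of $\Sigma$ together with a collar. It is thus the disk bundle associated to $M\to M/S^1$, which is $(T\x D^2)/\Z_m$.

Give $T$ a $\Z_m$-invariant complex structure, compatible with the orientation of $Y$. At a collapsed point the toric complex structure is determined by the oriented tangent and normal planes of $\Sigma$. So it agrees up to isotopy with the product complex structure or its conjugate, and conjugation preserves toric resolutions. Joining the two halves, we find that $\wh Y$ is diffeomorphic to a complex resolution of $(T\x\mathbf{CP}^1)/\Z_m$.

This surface is ruled over $T/\Z_m=\mathbf{CP}^1$, so it is rational. It is also elliptically fibered over $\mathbf{CP}^1/\Z_m$ with fiber $T$, and a fixed point of $\Z_m$ on $T$ gives a section. Its relatively minimal model is therefore a rational elliptic surface with a section, which is $E(1)$.
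\end{proof}

Let $R$ be a closed simply connected $4$-manifold with $b^+=1$. A characteristic class $c$ has two Seiberg--Witten invariants $SW_R^\pm(c)$, one for each chamber. We use the following facts; see \cite{KM} and \cite[\S5]{FS}.
\begin{enumerate}
\item[(i)] If $c^2\ge2e(R)+3\sigma(R)$, the two invariants differ by $\pm1$. Otherwise both vanish.
\item[(ii)] Fix a generic metric, with self-dual harmonic form $\omega$. For all but finitely many $c$, the invariant vanishes in the chamber selected by the sign of $c\cdot\omega$. If the scalar curvature is positive, then one of the two invariants vanishes for every $c$.
\item[(iii)] Let $T$ be a homologically essential smooth fiber in a cusp neighborhood, with $\pi_1(R\sm T)=1$. Knot surgery on $T$ with a knot $K$ multiplies the series $\sum_{c\cdot T=0}SW_R^\pm(c)\,e^{c}$ by $\Delta_K(e^{2T})$.
\end{enumerate}
By (i) and (ii), the number
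\[ \|R\|=\max_{c,\,\pm}\,|SW^\pm_R(c)| \]
is finite. It is an invariant of oriented diffeomorphism, and $\|R\|\le1$ if $R$ has a metric of positive scalar curvature.

\begin{prop}\label{sw}
Let $\wh Y_n$ be the result of knot surgery on $T\subset\wh Y$ with the knot $K_n$. Then $\|\wh Y_n\|\ge2n$.
\end{prop}

\begin{proof}
By Proposition~\ref{ell}, fact (iii) applies to $T\subset\wh Y$. The canonical class $c$ of the elliptic surface satisfies $c\cdot T=0$ and $c^2=2e+3\sigma$, and so does each $c+2jT$. Put $a_j=SW^+_{\wh Y}(c+2jT)$. The class of $T$ is nonzero and has square zero, so $T\cdot\omega\neq0$. By (i) and (ii) we can orient $T$ so that $a_j=0$ for $j\gg0$ and $a_j=\pm1$ for $j\ll0$. Let $j$ be the largest index with $a_j\ne0$. By (iii) and \eqref{alex},
\[ SW^+_{\wh Y_n}\big(c+2(j+1)T\big)=\pm2n\,a_j. \qedhere \]
\end{proof}

\section{Cyclic group actions: Equivariant knot surgery}

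Let $X$ be admissible, and let $\alpha\subset T_1$ be as in Proposition~\ref{disks}. Perform the surgery of \S\ref{knot} on $T_1$, and its translates under $G$ on $T_2,\dots,T_d$. The result is a smooth $G$-manifold $X(n)$.

\begin{prop}\label{main}
Each $X(n)$ is diffeomorphic to $X$ and equivariantly homeomorphic to $X$. Each equivariant diffeomorphism type, even up to automorphisms of $G$, occurs for only finitely many $n$. Hence the action of $G$ on $X$ has infinitely many exotic copies.
\end{prop}

\begin{proof}
The cancelling disks for $T_j$ miss the other tori, so they survive surgery on them. Applying Proposition~\ref{smooth} to one torus at a time gives $X(n)\cong X$. Disks belonging to different tori may intersect, and this diffeomorphism need not be equivariant.

Let $U$ be a small invariant regular neighborhood of $\Sing(X)$, and let $W=(X\sm\operatorname{int}U)/G$. Each component of $U$ contains a fixed point and so is invariant. Each component of $\bd W$ is the link of a toric cone, hence a lens space or $S^3$. By Proposition~\ref{toric}, $\pi_1(W)=G$. The torus $T\subset W$ lifts to $X$, so $\pi_1(T)\to\pi_1(W)$ is trivial. Propositions~\ref{disks} and~\ref{top} now give a homeomorphism from $W_n=(X(n)\sm\operatorname{int}U)/G$ to $W$ which is the identity on the boundary and on $\pi_1$. Its lift to universal covers is equivariant, and on the boundary of each component of $U$ it equals an element of $G$. Extend it over that component by the same element. Since $G$ is abelian, the result is an equivariant homeomorphism $X(n)\to X$.

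Choose the subdivisions defining $\wh Y$ to include all the rays of $X$. Then $\wh Y$ is a resolution of $X/G$, it contains $W$, and
\[ \wh Y_n=W_n\cup(\wh Y\sm\operatorname{int}W). \]
Suppose that infinitely many $X(n)$ are equivariantly diffeomorphic to $X(n_0)$, up to automorphisms of $G$. These diffeomorphisms preserve the singular sets. By uniqueness of invariant tubular neighborhoods, applied first at isolated points and intersection points and then along the spheres, they induce diffeomorphisms $W_n\to W_{n_0}$. The mapping class group of $\bd W$ is finite \cite{Bo,Ce}, so infinitely many of these have isotopic restrictions to the boundary. The corresponding $W_n$ are diffeomorphic to one another relative to the boundary. Then infinitely many $\wh Y_n$ are diffeomorphic as oriented manifolds, contrary to Proposition~\ref{sw}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Apply Proposition~\ref{main} to $X=Z=S^2\x S^2$ in Model I. The group $G$ lies in the circle and is free off the four vertices. So its action is pseudofree and homologically trivial, as is any action topologically conjugate to it.

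Suppose that $X(n)$ has an invariant metric of positive scalar curvature. Then the orbifold $X(n)/G$ has such a metric. We pass from it to $\wh Y_n$ by inserting one ray at a time. Inserting $u$ in $\la v,v'\ra$ amounts to taking an orbifold connected sum, at the cone point, with the toric orbifold with rays $v,v',-u$, oppositely oriented. That orbifold is a quotient of the round $S^5$ by a compact group of isometries with finite stabilizers, so it is positively curved. The Gromov--Lawson construction \cite{GL} is equivariant for the local group at the cone point, so it applies to these sums. Thus $\wh Y_n$ has positive scalar curvature and $\|\wh Y_n\|\le1$. This contradicts Proposition~\ref{sw}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
A smooth complete fan with $k+3$ rays, $k\ge2$, defines a surface diffeomorphic to $\CP\#k\CPb$. The fans of Proposition~\ref{toric} have $5$, $6$ and $9$ rays. They serve for $d$ prime to $6$, for $d$ odd and for $d$ even, respectively. Subdivide until there are $k+3$ rays, and apply Proposition~\ref{main}.
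\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $d=|G|$. The group $SL_2(\Z)$ acts transitively on the elements of order $d$ in $T^2$. After a change of basis we may therefore assume that $G$ is the subgroup of Model II if $d$ is odd, and that of Model III if $d$ is even. Take a smooth common subdivision of the given fan and the corresponding fan of Proposition~\ref{toric}. It defines an iterated toric blowup of the given surface, and this blowup is admissible. Proposition~\ref{main} applies.
\end{proof}

\section{Final comments}

The question of \cite{FSS} singles out the $K3$ surface, and we have not answered it there. Our method cannot work on a manifold with $b^+>1$ and nonzero Seiberg--Witten invariant, since knot surgery on an essential fiber would change that invariant. It also needs an essential class of square zero, so it says nothing about $S^4$ or about $\CP$ itself. Among simply connected manifolds with such a class, $S^2\x S^2$ has the least possible Euler characteristic.

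The action copied in Theorem~\ref{A} has rotation numbers $(2,\pm3)$ and $(1,\pm6)$. It would be interesting to know whether a product of two rotations of odd order on $S^2\x S^2$ has an exotic copy, and whether the blowups in Theorem~\ref{C} can be omitted.

\begin{thebibliography}{HKM}

\bibitem[Ba]{Ba} D. Baraglia, \emph{Equivariant Seiberg--Witten theory}, arXiv:2406.00642.

\bibitem[Bo]{Bo} F. Bonahon, \emph{Diff\'eotopies des espaces lenticulaires}, Topology \textbf{22} (1983).

\bibitem[Ce]{Ce} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.

\bibitem[Ch]{Ch} W. Chen, \emph{On the orders of periodic diffeomorphisms of $4$-manifolds}, Duke Math. J. \textbf{156} (2011).

\bibitem[CK]{CK} W. Chen and S. Kwasik, \emph{Symmetries and exotic smooth structures on a $K3$ surface}, J. Topol. \textbf{1} (2008).

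\bibitem[E]{E} A. Edmonds, \emph{Aspects of group actions on four-manifolds}, Topology Appl. \textbf{31} (1989).

\bibitem[F1]{F1} R. Fintushel, \emph{Circle actions on simply connected $4$-manifolds}, Trans. Amer. Math. Soc. \textbf{230} (1977).

\bibitem[F2]{F2} R. Fintushel, \emph{Classification of circle actions on $4$-manifolds}, Trans. Amer. Math. Soc. \textbf{242} (1978).

\bibitem[FS]{FS} R. Fintushel and R. Stern, \emph{Knots, links, and $4$-manifolds}, Invent. Math. \textbf{134} (1998).

\bibitem[FSS]{FSS} R. Fintushel, R. Stern and N. Sunukjian, \emph{Exotic group actions on simply connected smooth $4$-manifolds}, J. Topol. \textbf{2} (2009); arXiv:0902.0963.

\bibitem[FQ]{FQ} M. Freedman and F. Quinn, \emph{Topology of $4$-manifolds}, Princeton Univ. Press, 1990.

\bibitem[Fu]{Fu} W. Fulton, \emph{Introduction to toric varieties}, Princeton Univ. Press, 1993.

\bibitem[G]{G} R. Gompf, \emph{Sums of elliptic surfaces}, J. Differential Geom. \textbf{34} (1991).

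\bibitem[GS]{GS} R. Gompf and A. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

\bibitem[GL]{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980).

\bibitem[HT]{HT} I. Hambleton and L. Taylor, \emph{A guide to the calculation of the surgery obstruction groups for finite groups}, Surveys on surgery theory, Vol. 1, Princeton Univ. Press, 2000.

\bibitem[HKM]{HKM} M. Hughes, S. Kim and M. Miller, \emph{Branched covers of twist-roll spun knots}, preprint, 2024.

\bibitem[I]{I} Z. Iwase, \emph{Dehn-surgery along a torus $T^2$-knot}, Pacific J. Math. \textbf{133} (1988).

\bibitem[KR]{KR} H. J. Kim and D. Ruberman, \emph{Topological triviality of smoothly knotted surfaces in $4$-manifolds}, Trans. Amer. Math. Soc. \textbf{360} (2008).

\bibitem[KM]{KM} P. Kronheimer and T. Mrowka, \emph{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. \textbf{1} (1994).

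\bibitem[Ma]{Ma} Y. Matsumoto, \emph{On $4$-manifolds fibered by tori}, Proc. Japan Acad. Ser. A \textbf{58} (1982).

\bibitem[Mi]{Mi} J. Miyazawa, \emph{A gauge theoretic invariant of embedded surfaces in $4$-manifolds and exotic $P^2$-knots}, preprint, 2023.

\bibitem[Mo]{Mo} J. M. Montesinos, \emph{On twins in the four-sphere I}, Quart. J. Math. \textbf{34} (1983).

\bibitem[O]{O} OpenAI, \emph{Exotic four-spheres detected by Khovanov homology}, preprint, December 2026.

\bibitem[S]{S} C. Sung, \emph{Finite group actions and $G$-monopole classes on smooth $4$-manifolds}, arXiv:1108.3875.

\bibitem[U]{U} M. Ue, \emph{Exotic group actions in dimension four and Seiberg--Witten theory}, Proc. Japan Acad. Ser. A \textbf{74} (1998).

\end{thebibliography}

\end{document}
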